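\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Wc}{\mathring{W}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\title[Sparse connection graphs and the Tracy--Widom law]{Sparse connection graphs and the Tracy--Widom law for sparse kernel random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
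Methods based on the graph connection Laplacian link similar observations and label each link by the best alignment. We find the limiting law of the leading eigenvalues of the resulting matrix when the data are pure noise and the mean degree lies between $n^{\delta}$ and $n^{1/3-\delta}$. After centering at the spectral radius of the universal cover of the graph, the eigenvalues at the edge converge to the Airy point process. This holds in every polynomial dimension away from explicit critical values, and we find the sharp dimension below which noise creates outliers. In particular, above that dimension the second eigenvalue of a sparse random geometric graph has Tracy--Widom fluctuations around this centering. The results follow from an edge universality theorem for sparse kernel matrices, in which no two rows are assumed independent.
\end{abstract}

\maketitle

\section{Introduction}

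The graph connection Laplacian (GCL) \cite{SW} extracts geometry from data that are observed only up to a group of transformations. Similar observations are joined by an edge, the edge carries the transformation that aligns them best, and the leading eigenvectors of the resulting block matrix are used to organize the data. Its best known use is class averaging in cryo-electron microscopy \cite{SZSH}, where the images are dominated by noise. One therefore needs to know which eigenvalues noise alone can produce.

\subsection{On the null model for class averaging}\label{ss:model}
An image is a vector in $\mathbb{R}^p$ indexed by a polar grid with $N_r$ angles. The $N_r$-th roots of unity $g$ act on images by cyclic shifts, written $g\circ Z$. Normalized white-noise images $Z_1,\dots,Z_n$ are independent and uniform on the unit sphere. Given a mean degree $K$, choose $T$ so that $N_r\,\PP(\sqrt p\,\langle Z_1,Z_2\rangle\ge T)=K/n$. Put $S_{ii}=0$ and
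\begin{equation}\label{eq:S}
S_{ij}=g_{ij}\,\mathbf 1\{\sqrt p\,\langle Z_i,g_{ij}\circ Z_j\rangle\ge T\},\qquad
g_{ij}=\operatorname*{argmin}_g\|Z_i-g\circ Z_j\| .
\end{equation}
The matrix $S$ is Hermitian. Writing each $g_{ij}$ as a $2\times2$ rotation gives the block matrix of the GCL, which has the same eigenvalues twice. For $N_r=1$, $S$ is the adjacency matrix of the random geometric graph on the sphere.

For a Hermitian matrix $H$ with zero diagonal, let $\rho(H)$ be the norm of the operator with edge weights $|H_{ij}|$ on the universal covering forest of the graph $\{H_{ij}\neq0\}$. Thus $\rho(S)$ depends only on the graph, and not on the connection.

\subsection{Motivation: the impact of noise on the top of the spectrum}
El Karoui and Wu \cite{EW} posed the null problem for the GCL in order to judge how far the output of class averaging can be trusted. They showed that the spectral distribution is asymptotically deterministic. They reduced it to a Gaussian model when the block rows, or \emph{strips}, are independent, and obtained the semicircle law for a class of independent blocks. Robustness in the presence of signal is studied in \cite{EW2}.

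Three difficulties separate these results from a significance test. The strips of \eqref{eq:S} are dependent. The graphs used in practice are sparse. Finally, a test needs the law of single eigenvalues, which the spectral distribution does not see.

\subsection{Our contribution -- Edge universality with dependent sparse strips}
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_\beta$ point process, that is, the limit of $n^{2/3}(\lambda_j-2)$ for the GOE ($\beta=1$) or the GUE ($\beta=2$). The law of $\mathfrak a_1$ is the Tracy--Widom law $F_\beta$.

\begin{theorem}\label{thm:app}
Fix $\delta>0$, and let $n^\delta\le K\le n^{1/3-\delta}$ and $n^\delta\le p\le n^{1/\delta}$. Let $\beta=1$ if $N_r\le2$ and $\beta=2$ otherwise. Put
\[
\theta_j=\sqrt K\,\Big(\frac{2\log(nN_r/K)}{p}\Big)^{j/2},
\]
and assume $|\theta_j-1|\ge\delta$ for all $j\ge1$. There is $c_0>0$ such that the eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $S$ not exceeding $(2+c_0)\sqrt K$ satisfy, for every fixed $k$,
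\[
\frac{n^{2/3}}{\sqrt K}\big(\lambda_j-\rho(S)\big)_{j\le k}\ \Longrightarrow\ (\mathfrak a_j)_{j\le k}.
\]
If $\theta_1\le1-\delta$, then with probability tending to one no eigenvalue exceeds $(2+c_0)\sqrt K$, apart from the Perron eigenvalue when $N_r=1$.
\end{theorem}

So when $p\ge(2+\delta)K\log(nN_r/K)$, the top nontrivial eigenvalue of $S$ gives an asymptotically exact test. The constant $2$ is sharp (Remark \ref{rem:sharp}). In the same range, the second eigenvalue of the random geometric graph is at most $\rho(S)$ with probability tending to $F_1(0)\approx0.83$. This is the one-sided Ramanujan property, whose probability for random regular graphs was found in \cite{HMY}. The theorem cannot be obtained from closeness in total variation to an Erd\H{o}s--R\'enyi graph, since triangle counts distinguish the two models when $p\ll K^3$ \cite{LMSY1}.

For sparse matrices with independent entries, Tracy--Widom limits were proved by Lee and Schnelli \cite{LS} for $K\gg n^{1/3}$. For smaller $K$ a random centering is necessary \cite{HLY,HK}, and Huang and Yau \cite{HY} proved the Tracy--Widom law around such a centering. Theirs is the result closest to ours. For dense inner-product kernels, spectral distributions were found in \cite{EK,CS,LY} and limits of the norm in \cite{FM,KNH}. Edge universality for sample covariance matrices with dependent coordinates was proved recently in \cite{CL,MFM,MYZ}. For sparse geometric graphs, the semicircle law and bounds on the order of the second eigenvalue are known \cite{LMSY2,BB,CZ}. To our knowledge, no fluctuation result at the edge of the bulk was known for these graphs in the range where their geometry is detectable.

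Our main tool replaces the independence of strips. We show that polynomials of bounded degree cannot tell a strip, given the rest of the matrix, from a strip with formally independent entries whose moments are flat functions of the data. The geometry then enters only through a few small bilinear forms in the resolvent. We bound these and verify the loop equations, which characterize the Airy process by a theorem of Bourgade and Huang \cite{BH}.

We do not treat the degree-normalized matrix $D^{-1}S$, degrees outside the stated range, or the critical windows $\theta_j\to1$.

\subsection{Organization of the paper}
Section \ref{sec:theory} states the general theorem and proves the replacement lemma. Section \ref{sec:edge} locates the edge, and Section \ref{sec:limit} identifies the limit. Section \ref{sec:app} proves Theorem \ref{thm:app}. The Appendix contains technical results.

\textbf{Notations.} We write $X\prec Y$, or $X=O_\prec(Y)$, if for all $\varepsilon,D>0$ the event $|X|>n^\varepsilon Y$ has probability at most $n^{-D}$ for large $n$. A quantity is \emph{negligible} if it is $\prec n^{-D}$ for every $D$. All our variables have polynomially bounded moments, so such bounds pass to expectations. They also pass to maxima over polynomially many indices. The letter $c$ denotes positive constants depending only on $\delta$. For $f\in\mathbb C^n$, $\langle f\rangle=n^{-1}\sum_wf_w$. The operator $\EE_x$ integrates out $Z_x$, and $Q_x=1-\EE_x$. A quantity with superscript $(x)$ does not depend on $Z_x$. Unless we say otherwise, it is computed with the index $x$ deleted and the missing entries set to zero.

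\section{Theory}\label{sec:theory}

Let $Z_1,\dots,Z_n$ be independent with law $\mu$ on a measurable space, and let $A$ be a complex Hermitian kernel. Both may depend on $n$. We study the matrix
\[
H_{xw}=A(Z_x,Z_w)\quad(x\ne w),\qquad H_{xx}=0 .
\]
A kernel $B$ also denotes the integral operator on $L^2(\nu)$, where $\nu=n\mu$, and $B*B'$ is the kernel of the composition. Powers of kernels are pointwise. Norms $\|f\|_k$ of functions refer to $\mu$. We put $W_j=|A|^{2j}$ and $W=W_1$.

\medskip\noindent\textbf{Assumption A.} For a small fixed $\delta>0$ there is $q$ with $n^\delta\le q^2\le n^{1/3-\delta}$ such that the following hold, with $\alpha=q^2/n\le n^{-2/3-\delta}$.
\begin{itemize}
\item[(A1)] $|A|\le C/q$, and $\int W_j(Z_1,\cdot)\,d\nu=\kappa_j+O_\prec(\alpha)$ for numbers $\kappa_j$ with $\kappa_1=1$.
\item[(A2)] For each monomial $B=A^i\bar A^j$ with $i+j\ge1$, there is a kernel $B^\flat$ such that $|B^\flat|\le n^{o(1)}q^{2-i-j}/n$ and the operator norm $\|B-B^\flat\|$ is negligible.
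\item[(A3)] $n(W*W)(Z_1,Z_2)=1+O_\prec(n^{-\delta})$. Moreover, either $A$ is real ($\beta=1$), or $n(A^2*A^2)(Z_1,Z_2)\prec n^{-\delta}$ ($\beta=2$).
\item[(A4)] $A$ has no eigenvalue in $(1-\delta,1+\delta)$, and $\|Af\|_k\le n^{o(1)}(\|Af\|_2+\|f\|_2)$ for every fixed $k$ and all $f$.
\end{itemize}

\noindent\emph{About Assumption A.} Conditions (A1) and (A3) say that expected degrees and codegrees are nearly constant. Condition (A2) says that the sparse kernel has a \emph{dense model}, a notion we borrow from additive combinatorics \cite{RTTV}. In our examples $B^\flat$ is the low-degree part of $B$, as in \cite{CS,LY}. Hypercontractivity assumptions like the one in (A4) appear in \cite{MMM}. By averaging, we may assume that $B^\flat$ is Hermitian and that $\flat$ commutes with conjugation. We may also assume $0\le\kappa_j\le C_jq^{2-2j}$.

\begin{theorem}\label{thm:main}
Under Assumption A there is $c_0=c_0(\delta)>0$ such that the eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $H$ not exceeding $2+c_0$ satisfy, for every fixed $k$,
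\[
n^{2/3}\big(\lambda_j-\rho(H)\big)_{j\le k}\ \Longrightarrow\ (\mathfrak a_j)_{j\le k}.
\]
If $\|A\|\le1-\delta$, then with probability tending to one $H$ has no eigenvalue above $2+c_0$.
\end{theorem}

The proof is completed in Section \ref{sec:limit}.

\subsection{Replacing a strip}
Fix $x$, and let $h=(H_{xw})_{w\ne x}$, viewed as a row vector. Define a linear functional on polynomials in $h,\bar h$ by
\[
\EE^\flat\prod_wh_w^{i_w}\bar h_w^{j_w}=\prod_w(A^{i_w}\bar A^{j_w})^\flat(Z_x,Z_w),\qquad 1^\flat=1 .
\]
It depends on $Z_x$ and need not be positive, but under it the entries of $h$ are formally independent. Put $h^\flat=\EE^\flat h$. Then $\|h^\flat\|^2\prec\alpha$.

\begin{lemma}\label{lem:strip}
Let $\Pi$ be a polynomial of bounded degree in $h,\bar h$ whose coefficients do not depend on $Z_x$, and let $\varphi$ be a deterministic function. Up to a negligible error,
\[
\EE_x[\varphi(Z_x)\Pi]=\EE_x[\varphi(Z_x)\,\EE^\flat\Pi].
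\]
\end{lemma}

\begin{proof}
It suffices to treat a product $\prod_lB_l(Z_x,Z_{w_l})$ with distinct $w_l$. Replace the $B_l$ by $B_l^\flat$ one at a time. Each error has the form $\EE_x[f(Z_x)(B_l-B_l^\flat)(Z_x,Z_{w_l})]$, where $f$ does not depend on $Z_{w_l}$. By (A2), its $L^2$ norm in the variable $Z_{w_l}$ is negligible.
\end{proof}

\subsection{Consequences of Lemma \ref{lem:strip}}
Put $\Wc_{xw}=|H_{xw}|^2-1/n$ for $w\neq x$, and $\Wc_{xx}=0$.

\begin{corollary}\label{cor:ld}
Let the vector $v$, the matrix $M$ with zero diagonal, and the bound $a$ be independent of $Z_x$.
\begin{itemize}
\item[(a)] $(\Wc v)_x\prec n^{-c}\|v\|_\infty$ and $\EE_x|(\Wc v)_x|^2\prec n^{-c}\langle|v|^2\rangle$.
\item[(b)] If $h^\flat v\prec a$, then $hv\prec a+\|v\|_\infty/q+\|v\|/\sqrt n$.
\item[(c)] If $\|h^\flat M\|_\infty+\|Mh^{\flat*}\|_\infty+|h^\flat Mh^{\flat*}|\prec a$, then
\[
hMh^*\prec a+\max|M_{ww'}|/q+\|M\|_{\rm HS}/n .
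\]
\end{itemize}
\end{corollary}

\begin{proof}
Let $\chi_w$ be independent centered Bernoulli$(\alpha)$ variables divided by $q$. By \cite[Lemma 3.8]{EKYY}, the bounds (b) and (c) hold for $\chi$ with $a=0$. The formal moments of $h_w-h_w^\flat$ vanish at order one, and at order $k\ge2$ they are at most $n^{o(1)}q^{2-k}/n\le n^{o(1)}\EE\chi_w^k$. Expand our forms in $h-h^\flat$. Their formal moments are then bounded, up to $n^{o(1)}$, by the true moments of the same polynomials in $\chi$ with coefficients replaced by their moduli. Lemma \ref{lem:strip} now gives (b) and (c).

The same argument applies to the variables $q(|h_w|^2-W^\flat(Z_x,Z_w))$, and a second moment computation gives the mean square bound for them. For (a) it remains to bound $\sum_w\xi_wv_w$, where $\xi_w=W^\flat(Z_x,Z_w)-1/n$. Let $\xi'$ be built from an independent copy of $Z_x$. By (A1)--(A3) and Hoeffding's inequality, $\sum_w\xi_w\xi'_w\prec n^{-1-\delta}$. Fact \ref{fact:orth} gives $\sum_w\xi_wv_w\prec n^{-\delta/2}\|v\|/\sqrt n$.
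\end{proof}

For $z=E+i\eta$ put $G=(z-H)^{-1}$, $\gamma_x=G_{xx}$, $m=\langle\gamma\rangle$ and $b=z-m$. Schur's formula gives
\begin{equation}\label{eq:cav}
\frac1{\gamma_x}=b^{(x)}-\Sigma_x-O_x,\qquad \Sigma_x=\sum_w\Wc_{xw}\gamma_w^{(x)},
\end{equation}
with $O_x=\sum_{w\ne w'}h_wG^{(x)}_{ww'}\bar h_{w'}$. We also use
\begin{equation}\label{eq:ids}
\begin{gathered}
G=G^{(x)}+G_{\cdot x}G_{x\cdot}/\gamma_x,\qquad G_{xw}=\gamma_x(hG^{(x)})_w\quad(w\ne x),\\
\eta\|Gv\|^2=|\im v^*Gv| .
\end{gathered}
\end{equation}
Let $\msc=(z-\sqrt{z^2-4})/2$.

\begin{corollary}\label{cor:weak}
If $|E|\le n^{o(1)}$ and $n^{-2/3}/\log n\le\eta\le2$, then $G_{xw}-\msc\mathbf 1_{x=w}\prec n^{-c}$ and $O_x\prec n^{-c}$.
\end{corollary}

\begin{proof}
Suppose the entries of $G^{(x)}$ are bounded. By \eqref{eq:ids}, its rows and columns have norm at most $C\eta^{-1/2}$. Corollary \ref{cor:ld} therefore applies with $a=\sqrt{\alpha/\eta}\le n^{-c}$. It shows that $\Sigma_x$, $O_x$ and the off-diagonal entries of $G$ are $\prec n^{-c}$. Also $|m-m^{(x)}|\le C/(n\eta)$. Hence $1/\gamma_x=z-m+O_\prec(n^{-c})$ for every $x$. The equation $m(z-m)=1$ is stable up to the square root of the error. The usual continuity argument in $\eta$, started at $\eta=2$ \cite[Section 3]{EKYY}, finishes the proof.
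\end{proof}

\section{Locating the edge}\label{sec:edge}

The edge is random, and we will condition on its position. Call a probability measure $\Phi\,d\PP/\EE\Phi$ a \emph{tilt of size} $\omega\le n^{-1/3}$ if $0\le\Phi\le1$, $\EE\Phi\ge n^{-2}$, and there are $\Phi^{(x)}\in[0,1]$ with $\Phi-\Phi^{(x)}\prec\omega\Phi$ up to a negligible error. The measure $\PP$ is a tilt of size $0$.

Bounds under $\PP$ remain true under a tilt. Since $\Phi$ and $\Phi^{(x)}$ are comparable, bounds under a tilt are preserved by $\EE_x$. For the same reason we have a \emph{transfer rule}: a bound for a function of $(Z_w)_{w\ne x}$ and of an extra independent point $Z_0$ remains true when $Z_0$ is replaced by $Z_x$.

The next lemma is a recursive moment estimate in the style of \cite{Ch,LS}.

\begin{lemma}\label{lem:stein}
Under a tilt of size $\omega$, suppose that
\[
\cD=\frac1n\sum_xQ_xX_x+O_\prec(a_0),\qquad \EE_x|Q_xX_x|\prec a_1,\qquad \cD-\cD^{(x)}\prec a_2,
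\]
with deterministic $a_i$. Then $\cD\prec a_0+\sqrt{a_1a_2}+a_2+\omega a_1$.
\end{lemma}

\begin{proof}
Insert the expansion for one factor $\cD$ in $\EE\,\Phi|\cD|^{2k}$. In the $x$-th term we may subtract from $\Phi\cD^{k-1}\bar\cD^k$ its version with superscript $(x)$. Bound the difference by quantities with superscript $(x)$, and integrate over $Z_x$. This gives
\[
\EE\,\Phi|\cD|^{2k}\prec\EE\,\Phi\big[(a_0+\omega a_1)(|\cD|+a_2)^{2k-1}+a_1a_2(|\cD|+a_2)^{2k-2}\big].
\]
H\"older's inequality concludes.
\end{proof}

\subsection{A self-consistent equation}
By Corollary \ref{cor:ld}(a), $\Sigma_x\prec n^{-c}$. Fix $J$ with $cJ\ge10$, and let $f_j(s)$ be the Taylor polynomial of degree $J$ of $(b-s)^{-j}$ at $s=0$. Let $\cR_j(b;m_2,\dots,m_J)$ be the formal expectation of $f_j(s)$ when $s$ has mean zero and cumulants $\kappa_lm_l$, $2\le l\le J$. For $\re b\ge1/2$ and bounded $m_l$ we have $\cR_j=b^{-j}+O(q^{-2})$, and likewise for derivatives.

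By contraction, the equations $m_j=\cR_j$, $2\le j\le J$, have a unique bounded solution. Evaluate $\cR_1$ there and put $L(b)=b+\cR_1$. The function $L$ is analytic, real on the real axis, and equal to $b+1/b+O(q^{-2})$. It has a real critical point $b_*=1+O(q^{-2})$. For general $m_1,\dots,m_J$, put $e_j=m_j-\cR_j$. Linearizing at $b_*$ gives
\begin{equation}\label{eq:lin}
b+m_1-L(b)=\sum_{j\le J}\ell_je_j+O\big((|b-b_*|+|e|)\,|e|\big),
\end{equation}
with deterministic $\ell_1=1$ and $\ell_j=O(q^{-2})$ for $j\ge2$. Put $F(\gamma)=\sum_j\ell_j\gamma^j$.

The following lemma applies to any variables satisfying \eqref{eq:cav}, not only to the resolvent. In it $m_j=\langle\gamma^j\rangle$.

\begin{lemma}\label{lem:sce}
Work under a tilt of size $\omega$, and let $\max(\omega,n^{-1/2})\le\Psi\le n^{-1/4}$. Suppose \eqref{eq:cav} holds with $\re b\ge2/3$ and $O_x\prec n^{-c}$. Suppose that all $\gamma_w$ and $\gamma_w^{(x)}$, $w\neq x$, equal a bounded deterministic $\gamma_\circ$ up to $O_\prec(n^{-c})$, and that
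\[
|b-b^{(x)}|+\langle|\gamma-\gamma^{(x)}|\rangle+\EE_x|O_x|^2+\max_{k\le J}|\EE_x\Sigma_x^kO_x|\prec\Psi^2 .
\]
Then $\EE^\flat f_j^{(x)}(\Sigma_x)=\cR_j^{(x)}+O_\prec(\Psi)$ and $e_j\prec n^{-c}\Psi+n^{-1/2}$. Moreover,
\begin{equation}\label{eq:res}
e_j=\frac1n\sum_xQ_x\gamma_x^j+\frac1n\sum_xT_{x,j}+O_\prec(n^{-c}\Psi^2+\alpha),
\end{equation}
where $T_{x,j}=\cR_j^{(x)}-\cR_j+\EE_x[\gamma_x^j-f_j^{(x)}(\Sigma_x)]\prec\Psi^2$.
\end{lemma}

\begin{proof}
For a point $Z_0$ put $\varphi_l=nW_l^\flat(Z_0,\cdot)-\kappa_l$ and $V_l=n^{-1}\sum_w\varphi_l(Z_w)\gamma_w^l$. Let $V_{x,l}$ be the same quantity with $(Z_0,\gamma)$ replaced by $(Z_x,\gamma^{(x)})$. Under $\EE^\flat$, the variable $\Sigma_x$ has mean $V_{x,1}$ and higher cumulants $\kappa_lm_l^{(x)}+V_{x,l}+O_\prec(1/n)$. Hence
\begin{equation}\label{eq:flat}
\EE^\flat f_j^{(x)}(\Sigma_x)=\cR_j^{(x)}+\sum_ld_l^{(x)}V_{x,l}+O_\prec\big(\max_l|V_{x,l}|^2+1/n\big),
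\end{equation}
with bounded coefficients $d_l^{(x)}$. By (A1), $\EE_xV_{x,l}\prec\alpha$.

Suppose that all $V_{x,l}\prec a$, which is true for $a=1$. Take $Z_0$ independent of the sample. By Lemma \ref{lem:strip} and \eqref{eq:flat},
\[
\EE_w[\varphi_l(Z_w)\gamma_w^l]=\cR_l^{(w)}\int\varphi_l\,d\mu+\EE_w[\varphi_l(Z_w)U_w]
\]
up to a negligible error. Here
\[
U_w=\EE^\flat f_l^{(w)}(\Sigma_w)-\cR_l^{(w)}+\gamma_w^l-f_l^{(w)}(\Sigma_w)
\]
does not depend on $Z_0$, and $\EE_w|U_w|^2\prec(a+\Psi)^2$. We have $\int\varphi_l\,d\mu\prec\alpha$. Two independent copies of $\varphi_l$ have inner product $\prec n^{-\delta}$ in $L^2(\mu)$. For $l=1$ this is (A3), and for $l\ge2$ it holds because $\varphi_l\prec q^{-2}$. By Fact \ref{fact:orth}, $\EE_w[\varphi_l(Z_w)\gamma_w^l]\prec n^{-c}(a+\Psi)$. Therefore
\[
V_l=\frac1n\sum_wQ_w\big[\varphi_l(Z_w)(\gamma_w^l-\gamma_\circ^l)\big]+O_\prec\big(n^{-c}(a+\Psi)+n^{-1/2}\big).
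\]
Apply Lemma \ref{lem:stein} with $a_1=n^{-c}$ and $a_2=\Psi^2$, and then the transfer rule. This gives $V_{x,l}\prec n^{-c}(a+\Psi)+n^{-1/2}$. After finitely many iterations, $V_{x,l}\prec n^{-c}\Psi+n^{-1/2}$.

Now \eqref{eq:flat} and Lemma \ref{lem:strip} give the first claim and \eqref{eq:res}. The bound on $T_{x,j}$ follows by expanding $\gamma_x^j$ to first order in $O_x$. The bound on $e_j$ follows from \eqref{eq:res} and Lemma \ref{lem:stein}, with the same $a_1$ and $a_2$.
\end{proof}

\subsection{The random edge}
For complex $b$ with $|b-1|\le1/4$, define recursively
\[
r_x^{0}=\frac1b,\qquad r_x^{k+1}=\Big(b-\sum_w\Wc_{xw}\,r_w^{k,(x)}\Big)^{-1}.
\]
To keep these bounded, we replace the sum by $0$ when its modulus exceeds $1/4$. This has negligible probability. By Corollary \ref{cor:ld}(a) and induction, $r^{k+1}_x-r_x^k\prec n^{-c(k+1)}$, also after deleting boundedly many indices. Put
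\[
r=r^J,\qquad \hL(b)=b+\langle r\rangle,\qquad \hL=\hL(b_*).
\]

\begin{lemma}\label{lem:edge}
We have $\hL(b)-L(b)\prec n^{-1/2}$ and $\sum_w|r_w-r_w^{(x)}|\prec1$. For $b=b_*$ there are variables $\hL^{(x)}$ with $\hL-\hL^{(x)}\prec n^{-1-c}$, and
\[
\hL-L(b_*)=\frac1n\sum_xQ_xF(r_x)+O_\prec(\alpha).
\]
\end{lemma}

\begin{proof}
Subtract the recursions for $r_w$ and $r_w^{(x)}$, and iterate. This writes $r_w-r_w^{(x)}$ as a sum over self-avoiding paths from $w$ to $x$ of length $k\le J$. A path has weight $(b^{-2k-1}+O_\prec(n^{-c}))\prod\Wc$, the product being over its edges. Since $\sum_{w}|\Wc_{w'w}|\prec1$, we get $\sum_w|r_w-r_w^{(x)}|\prec1$. Moreover $\sum_w\Wc_{w'w}\prec n^{-c}$, even when boundedly many $w$ are omitted. Summing over the endpoint $w$ first therefore gives $\sum_{w\ne x}(r_w-r_w^{(x)})\prec n^{-c}$. So we can take $\hL^{(x)}=b_*+\langle r^{(x)}\rangle+1/(nb_*)$.

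Lemma \ref{lem:sce} applies to $\gamma=r$ under $\PP$, with $b^{(x)}=b$, $O_x\prec n^{-10}$ and $\Psi=n^{-1/2}$. Together with \eqref{eq:lin}, it gives the other two claims.
\end{proof}

From now on $r$ is taken at $b_*$. Fix $\sigma>0$ much smaller than $\delta$ and than all the constants $c$ below, and put $\epsilon=\sigma/100$. For a real number $E_0$ let
\[
\Phi=\exp\big(-n^{4/3+2\sigma}(\hL-E_0)^2\big).
\]
Call $E_0$ \emph{admissible} if $\EE\Phi\ge n^{-2}$. By Lemma \ref{lem:edge}, $\Phi$ then defines a tilt $\PP_{E_0}$ of size $n^{-1/3-c}$. Under it $\hL-E_0\prec n^{-2/3-\sigma}$, and in particular $E_0=2+O(n^{-c})$. Since $\int\Phi\,dE_0$ is constant, $\PP$ is a mixture of the measures $\PP_{E_0}$, and the inadmissible $E_0$ have total weight $o(1)$. We may therefore work under $\PP_{E_0}$, for an arbitrary sequence of admissible $E_0$.

\subsection{Estimates on the resolvent}
In general we put $E_{\max}=2+c_0$. If $\|A\|\le1-\delta$, then $\|H\|\prec1$ by Lemma \ref{lem:norm}, and we instead take $E_{\max}=n^{o(1)}$, at least $3$, with $\PP(\|H\|>E_{\max})\to0$. Let
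\[
\mathbf D=\{E_0-n^{-2/3}\log n\le E\le E_{\max},\ \ n^{-2/3}/\log n\le\eta\le1\}.
\]
For small $c_0$, (A4) shows that $1/\msc(z)$ stays at distance at least $c$ from the spectrum of $A$ on $\mathbf D$. Put $\psi=n^{-1/3}$ and $\tau=|z-E_0|^{1/2}$. Then $\psi\prec\sqrt\eta\le\tau$.

A \emph{test function} is a deterministic $\varphi$ with $\|\varphi\|_k\le n^{o(1)}$ for every $k$. A \emph{test vector} has entries $u_w=n^{-1/2}\varphi(Z_w)\gamma_w^j$, with $0\le j\le J$. We write $u^TGu'$ for the bilinear form.

\begin{proposition}\label{prop:apriori}
Uniformly on $\mathbf D$ and for all test vectors $u,u'$, the bounds
\begin{equation}\label{eq:Ht}
\im\gamma_x\prec t\sqrt\eta,\qquad b-b_*\prec t\tau,\qquad u^TGu'\prec t\,n^\sigma
\end{equation}
hold with $t=1$. Outside an event of negligible probability, $H$ has no eigenvalue in $[E_0+n^{-2/3+\epsilon},E_{\max}]$.
\end{proposition}

\begin{proof}
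Suppose that \eqref{eq:Ht} holds, with some $1\le t\le n^\epsilon$, at $z$ and at all points of $\mathbf D$ above $z$. Steps 1 to 6 show that it then holds with $t^{5/6}$.

\smallskip\noindent$\bullet$ \textbf{Step 1: Rows of $G$.} Put $\Psi=\sqrt t\,\psi$. By \eqref{eq:ids}, the rows and columns of $G$ and of $G^{(x)}$ have norm $\prec\sqrt n\,\Psi$. Hence $\langle|\gamma-\gamma^{(x)}|\rangle\prec\Psi^2$. For $s\ge\eta$, the matrix $G(E+is)-G(E+2is)$ has entries $\prec t\sqrt s$, by the resolvent identity, and squared row norms $\prec t/\sqrt s$. Summing over dyadic $s$ gives
\begin{equation}\label{eq:cube}
\sum_w\big(|G_{xw}|^3+|G_{wx}|^3\big)\prec t^2 .
\end{equation}

\noindent$\bullet$ \textbf{Step 2: Entries of $Gu$.} Put $\Upsilon_0=t\,n^{-1/6+\sigma/2}$. The vector $\bar u$ is within $O_\prec(t\sqrt\eta)$ of a test vector, because $\im\gamma_w\prec t\sqrt\eta$. Thus $\eta\|Gu\|^2\prec tn^\sigma+t\sqrt\eta\,\|Gu\|$, which gives
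\begin{equation}\label{eq:Gu}
\|Gu\|\prec t\,n^{\sigma/2}\eta^{-1/2}\prec\sqrt n\,\Upsilon_0 .
\end{equation}
By Step 1, $\|u-u^{(x)}\|_1\prec\sqrt n\,\Psi^2\le\Upsilon_0$.

Suppose that $\|Gu\|_\infty+\|u^TG\|_\infty\prec\Upsilon$ for all test vectors, where $\Upsilon_0\le\Upsilon\le\sqrt n\,\Psi$. This is true at the upper endpoint. Let $v=G^{(x)}u'^{(x)}$. The first identity in \eqref{eq:ids} gives
\begin{equation}\label{eq:v}
\|v\|_\infty\prec\Upsilon,\qquad \|v\|\prec\sqrt n\,(\Upsilon_0+\Psi\Upsilon),\qquad u^TGu'-u^{(x)T}v\prec\Upsilon^2 .
\end{equation}
For fixed $Z_x$, the vector $h^\flat/\sqrt\alpha$ is a test vector for the minor. By the transfer rule, $h^\flat v\prec\sqrt\alpha\,(tn^\sigma+\Upsilon^2)$. Corollary \ref{cor:ld}(b) then gives $hv\prec\Upsilon_0+n^{-c}\Upsilon$. By \eqref{eq:ids} and \eqref{eq:cube},
\begin{equation}\label{eq:Gux}
(Gu')_x=\gamma_x\,hv+\sum_wG_{xw}(u'-u'^{(x)})_w=\gamma_x\,hv+O_\prec(t^2n^{-1/2}).
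\end{equation}
The same argument applies on the left. So $\Upsilon$ improves to $\Upsilon_0+n^{-c}\Upsilon$, and after iterating we may take $\Upsilon=\Upsilon_0$.

\smallskip\noindent$\bullet$ \textbf{Step 3: Moments of $O_x$.} Let $f$ be a polynomial of degree at most $J$ with bounded coefficients. Separating the term $|h_w|^2\gamma_w^{(x)}$ from $\Sigma_x$ gives
\begin{equation}\label{eq:one}
\EE^\flat[f(\Sigma_x)h_w]=\sum_{i\le J}\frac{(A|A|^{2i})^\flat(Z_x,Z_w)\,(\gamma_w^{(x)})^i}{i!}\Big(\EE^\flat \partial^if(\Sigma_x)+O_\prec(1/n)\Big).
\end{equation}
There is a similar double sum for $\EE^\flat[f(\Sigma_x)h_w\bar h_{w'}]$. For fixed $Z_x$, the numerators in \eqref{eq:one} form $q^{-2i}\sqrt\alpha$ times a test vector for the minor. Multiply the double sum by $G^{(x)}_{ww'}$ and sum over $w\ne w'$. The missing diagonal and the errors $O_\prec(1/n)$ contribute $O_\prec(\alpha)$. Hence
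\begin{equation}\label{eq:first}
\EE_x[f(\Sigma_x)O_x]\prec\alpha\,t\,n^\sigma\le n^{-c}\psi^2 .
\end{equation}

Next, expand $O_x$ in $h-h^\flat$. Its constant, linear and quadratic parts are orthogonal under $\EE^\flat$. The constant part is $\prec\alpha tn^\sigma$. By \eqref{eq:v}, the linear part has formal second moments $\prec\alpha\Upsilon_0^2$. Let $z'$ be another point at which the hypothesis holds, or the conjugate of one. The quadratic parts contribute to $\EE_x[O_x(z)O_x(z')]$ the sum
\[
\frac1n\sum_{w\ne w'}G^{(x)}_{ww'}(z)\Big[(W*W)(Z_{w'},Z_w)\,G^{(x)}_{w'w}(z')+(A^2*A^2)(Z_{w'},Z_w)\,G^{(x)}_{ww'}(z')\Big],
\]
up to $O_\prec(\alpha\Psi^2)$. By (A3), and because $G$ is symmetric when $A$ is real,
\begin{equation}\label{eq:wick}
\EE_x[O_x(z)O_x(z')]=\frac{2}{\beta n^2}\tr G(z)G(z')+O_\prec(n^{-c}\psi^2).
\end{equation}
In particular $\EE_x|O_x|^2\prec\Psi^2$, and Lemma \ref{lem:sce} applies to the resolvent.

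\smallskip\noindent$\bullet$ \textbf{Step 4: The bilinear forms.} Fix $u'$, and write $Y_j(\varphi)=u^TGu'$ for $u_w=n^{-1/2}\varphi(Z_w)\gamma_w^j$. Put $\varphi A=\int\varphi(\xi)A(\xi,\cdot)\,d\nu(\xi)$. By \eqref{eq:Gux},
\[
Y_j(\varphi)=\frac1n\sum_xX_{x,j}+O_\prec(t^2),\qquad X_{x,j}=\sqrt n\,\varphi(Z_x)\gamma_x^{j+1}\,hv\prec\sqrt n\,\Upsilon_0 .
\]
To compute $\EE_xX_{x,j}$, replace $\gamma_x^{j+1}$ by $f^{(x)}_{j+1}(\Sigma_x)$, at a cost $\sqrt n\,\Upsilon_0\Psi$. Then use Lemma \ref{lem:strip} and \eqref{eq:one}. The terms $i\ge1$ contribute $O_\prec(tn^\sigma/q)$. In the term $i=0$, Lemma \ref{lem:sce} replaces $\EE^\flat f^{(x)}_{j+1}(\Sigma_x)$ by $\cR_{j+1}^{(x)}$, at a cost $q\Psi tn^\sigma$. Thus
\[
\EE_xX_{x,j}=\cR_{j+1}^{(x)}\,Y_0^{(x)}(\varphi A)+O_\prec(t^2n^{\sigma/2}).
\]
We apply Lemma \ref{lem:stein}, with $a_1=\sqrt n\,\Upsilon_0$ and $a_2=\Upsilon_0^2$, to two quantities:
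\[
\cR_1Y_j(\varphi)-\cR_{j+1}Y_0(\varphi)\qquad\text{and}\qquad Y_0(\varphi)-\cR_1Y_0(\varphi A).
\]
For the first, the summands are $\cR_1^{(x)}X_{x,j}-\cR^{(x)}_{j+1}X_{x,0}$, and the main terms of their conditional means cancel. For the second, the summands are $X_{x,0}$, and we assume that $\varphi A$ is also a test function. Both quantities are $\prec t^2n^{3\sigma/4}\le n^\sigma$.

Given a test function $\phi$ and a number $\zeta=\msc+O(n^{-c})$, solve $\varphi-\zeta\varphi A=\phi$. By (A4) and the choice of $\mathbf D$, both $\varphi A$ and $\varphi$ are test functions. Let $\zeta$ run through a fine net, and choose the point nearest to $\cR_1$. The second quantity gives $Y_0(\phi)\prec n^\sigma$. The first then gives $Y_j(\phi)\prec n^\sigma$.

\smallskip\noindent$\bullet$ \textbf{Step 5: The equation for $b$.} Put $X_x=F(\gamma_x)-F(r_x)$ and
\[
\cD=z-\hL-\big(L(b)-L(b_*)\big).
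\]
By \eqref{eq:lin} and Lemmas \ref{lem:sce} and \ref{lem:edge},
\begin{equation}\label{eq:D}
\cD=\frac1n\sum_xQ_xX_x+\frac1n\sum_{x,j}\ell_jT_{x,j}+O_\prec(n^{-c}\tau\psi).
\end{equation}
We claim that subtracting $F(r_x)$ has removed the large fluctuations caused by sparsity. We have
\[
\frac1{r_x}-\frac1{\gamma_x}=b_*-b^{(x)}+O_x+\sum_w\Wc_{xw}(\gamma_w^{(x)}-r_w^{(x)})+O_\prec(n^{-10}).
\]
Suppose $\langle|\gamma-r|^2\rangle\prec a$. Corollary \ref{cor:ld}(a) gives $\EE_x|\gamma_x-r_x|^2\prec t^2\tau^2+n^{-c}a$. Lemma \ref{lem:stein}, with $a_2=\Psi^2$, gives the same bound for $\langle|\gamma-r|^2\rangle$. By iteration we may take $a=t^2\tau^2$. Since $X_x=(\msc+O_\prec(n^{-c}))(1/r_x-1/\gamma_x)$, it follows, using \eqref{eq:first}, that
\begin{equation}\label{eq:QX}
\EE_x|Q_xX_x-\msc O_x|^2\prec n^{-c}\tau^2 .
\end{equation}
Also $\cD-\cD^{(x)}\prec t\tau\Psi^2$, because $L'(b_*)=0$ and $\hL-\hL^{(x)}\prec1/n$. Lemma \ref{lem:stein} now yields
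\[
\cD\prec t^{5/4}\psi^{3/2}\tau^{1/2}+n^{-c}\tau\psi .
\]

Write $L(b)-L(b_*)=U(b)^2$. Here $U$ is analytic and real on the real axis, and $U(b)=b^{1/2}-b^{-1/2}+O(n^{-c})$ for $\re b\ge2/3$, $|b|\le n^{o(1)}$. Then $U(b)^2=z-\hL-\cD$. So $U(b)$ is within $C\Delta$ of one of the two square roots of $z-\hL$, where $\Delta=\min(|\cD|/\tau,|\cD|^{1/2})$. Both roots have imaginary part $\prec\eta/\tau$ on $\mathbf D$, so, as in \cite{BMP}, we need not decide between them. We obtain
\begin{equation}\label{eq:imm}
|\im m|\le\im b\prec\eta/\tau+\Delta,\qquad b-b_*\prec\tau+\Delta .
\end{equation}
Using $\min(a,a')\le a^{1/3}a'^{2/3}$ on the first term in the bound for $\cD$, we find $\Delta\prec t^{5/6}\psi$.

\smallskip\noindent$\bullet$ \textbf{Step 6: The diagonal entries.} Let $M=-(G^{(x)}-G^{(x)*})/2i$, which is positive semidefinite. Then $|\im\gamma_x|=|\gamma_x|^2(\eta+hMh^*)$. By \eqref{eq:ids}, the entries of $M$ are $\prec t\sqrt\eta$. Moreover $\|M\|_{\rm HS}\prec n\Psi$ and $h^\flat Mh^{\flat*}\prec\alpha tn^\sigma$. Positivity gives $\|Mh^{\flat*}\|_\infty^2\prec t\sqrt\eta\,\alpha tn^\sigma$. By Corollary \ref{cor:ld}(a) and (c),
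\[
\im\gamma_x\prec\eta+|\im m|+\Psi+n^{-c}t\sqrt\eta\prec t^{5/6}\sqrt\eta .
\]

\noindent$\bullet$ \textbf{Conclusion.} By iteration, \eqref{eq:Ht} with $t=n^\epsilon$ implies \eqref{eq:Ht} with $t=1$. The latter is trivial for $\eta=1$. Suppose it holds at $z'=E+i\Lambda\eta$, where $1\le\Lambda\le n^{\epsilon/10}$. We have $\|G(z)v\|\le\Lambda\|G(z')v\|$ for all $v$. The resolvent identity gives $\gamma_x(z)-\gamma_x(z')\prec\Lambda^2\sqrt\eta$, so test vectors move by $O_\prec(\Lambda^2\sqrt\eta)$. With \eqref{eq:Gu} and $\|G\|\le1/\eta$, this gives \eqref{eq:Ht} at $z$ with $t=\Lambda^4$. Finitely many such steps cover $\mathbf D$.

Finally, take $\eta=n^{-2/3}$ and $E\ge E_0+n^{-2/3+\epsilon}$. Then \eqref{eq:imm}, with $t=1$, gives $\im m\prec n^{-\epsilon/4}\psi$. An eigenvalue within $\eta$ of $E$ would force $|\im m|\ge\psi/2$.
\end{proof}

\begin{remark}\label{rem:sharp}
Eigenvalues of $A$ above $1$ do create outliers. For fixed $z$, Step 2 gives $\Upsilon=\sqrt\alpha$, and the off-diagonal part of \eqref{eq:cube} is $\prec n^{-c}$. Keeping the term $w=x$ in \eqref{eq:Gux}, Step 4 becomes
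\[
Y_0(\varphi)=\msc u^Tu'+\msc Y_0(\varphi A)+O_\prec(n^{-c}).
\]
Let $A$ have a unit eigenfunction $\phi$ whose eigenvalue tends to $\theta\in(1,\infty)$, and take $\bar u=u'=n^{-1/2}(\phi(Z_w))_w$. Then $u'^*Gu'\to\msc/(1-\theta\msc)$, which has a pole at $\theta+1/\theta$. So $H$ has an eigenvalue tending to $\theta+1/\theta>2$.
\end{remark}

\section{Characterizing the limit: loop equations}\label{sec:limit}

Write $z=E_0+n^{-2/3}y$, and let $\xi_j$ be the eigenvalues of $H$ in the coordinate $y$. Put
\[
s(y)=n^{1/3}\big(E_0-b_*-m(z)\big)=\text{const}+\sum_j\frac1{\xi_j-y}.
\]
For non-real $y,y_1,\dots,y_k$, let $\Pi=\prod_is(y_i)$, and let $\Pi_i$ be the product without its $i$-th factor. Define
\[
\mathcal L=\EE_{E_0}\Big[\Big(s(y)^2-y+\Big(\frac2\beta-1\Big)s'(y)\Big)\Pi+\frac2\beta\sum_i\Pi_i\,\partial_{y_i}\frac{s(y)-s(y_i)}{y-y_i}\Big].
\]
We use the following case of \cite[Theorem 1.12]{BH}.

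\begin{theorem}[Bourgade--Huang]\label{thm:BH}
Let $\beta\in\{1,2\}$, and let $s$ be a real constant plus $\sum_j(\xi_j-y)^{-1}$, for a finite random configuration depending on $n$. Suppose that for every $k\ge0$, $\mathcal L\to0$ uniformly for $y,y_1,\dots,y_k$ in compact subsets of $\mathbb C\setminus\mathbb R$. Then $\sum_j\delta_{\xi_j}$ converges in law, for the vague topology, to the Airy$_\beta$ process.
\end{theorem}

\begin{proposition}\label{prop:loop}
The hypothesis of Theorem \ref{thm:BH} holds. Moreover, for $k\le6$, $\mathcal L\to0$ uniformly for arguments in $[1,n^\epsilon]\pm i$.
\end{proposition}

\begin{proof}
The estimates of Section \ref{sec:edge} hold with $t=1$, and extend to $\eta<0$ by conjugation. We have $\tau\le n^\epsilon\psi$ and $\msc=1+O(n^{-c})$. Also $s\prec1$ in the first case and $s\prec n^\epsilon$ in the second, so $\Pi,\Pi_i\prec n^{6\epsilon}$. Expanding $L$ at $b_*$ gives
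\begin{equation}\label{eq:l1}
n^{2/3}\cD=y-s(y)^2+O_\prec(n^{-\sigma}).
\end{equation}

We evaluate the two sums in \eqref{eq:D}. By \eqref{eq:first},
\[
\sum_j\ell_jT_{x,j}=m^{(x)}-m+\EE_xO_x^2+O_\prec(n^{-c}\psi^2).
\]
Moreover,
\begin{equation}\label{eq:dm}
m-m^{(x)}=\frac{(G^2)_{xx}}{n\gamma_x}=\frac{\gamma_x}n\big(1+h(G^{(x)})^2h^*\big)\prec\psi^2 .
\end{equation}
Since $\tr G^2=n^{4/3}s'$, \eqref{eq:wick} and \eqref{eq:dm} give
\begin{equation}\label{eq:l2}
n^{2/3}\cdot\frac1n\sum_{x,j}\ell_jT_{x,j}=\Big(\frac2\beta-1\Big)s'(y)+O_\prec(n^{-c}).
\end{equation}

In $\EE_{E_0}[\Pi\,Q_xX_x]$ we may replace $\Phi$ by $\Phi^{(x)}$. By \eqref{eq:QX}, the error is $O(n^{-c}\psi^2)$, since the tilt has size $n^{-c}\psi$. We may then replace $\Pi$ by
\[
\Pi-\Pi^{(x)}=\sum_i\Pi_i^{(x)}\big(s(y_i)-s^{(x)}(y_i)\big)+O_\prec(n^{6\epsilon}\psi^2).
\]
In \eqref{eq:dm}, the off-diagonal part of $h(G^{(x)})^2h^*$ is $-\partial_zO_x$. Corollary \ref{cor:ld}(a) applies to the diagonal part. Hence $s-s^{(x)}$ equals $\partial_yO_x+O_\prec(n^{-c}\psi)$, plus a term that does not depend on $Z_x$. By \eqref{eq:QX}, \eqref{eq:wick} and Cauchy's formula,
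\begin{equation}\label{eq:l3}
n^{2/3}\,\EE_x\big[Q_xX_x\,(s(y_i)-s^{(x)}(y_i))\big]=\frac2\beta\,\partial_{y_i}\frac{s(y)-s(y_i)}{y-y_i}+O_\prec(n^{-c}).
\end{equation}
Multiply \eqref{eq:D} by $n^{2/3}\Pi$, take expectations, and insert \eqref{eq:l1}, \eqref{eq:l2} and \eqref{eq:l3}. This gives $\mathcal L=O(n^{-\sigma/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:BH}, the $\xi_j$ converge vaguely to the Airy process. Proposition \ref{prop:apriori} excludes the eigenvalues below $E_{\max}$ with $\xi_j\ge n^\epsilon$. We exclude large $\xi_j\le n^\epsilon$ by a moment bound, following \cite{BMP,MFM}.

Let $y=l+i$ with $1\le l\le n^\epsilon$, and put $P=s(y)^2-y$. Both $s'(y)$ and the differentiated quotients with $y_i\in\{y,\bar y\}$ are bounded by $\im s(y)$. By linearity, Proposition \ref{prop:loop} applies with $P\bar P^2$ in place of $\Pi$. It gives
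\[
\EE_{E_0}|P|^4\le C\,\EE_{E_0}\big[(|P|^3+|P|^2|s|)\im s\big]+1 .
\]
Now $|s|\le|y|^{1/2}+|P|^{1/2}$ and $\im s\le(1+|P|)\,l^{-1/2}$. So $\EE_{E_0}|P|^4\le C$ once $l$ exceeds a constant, and then $\EE_{E_0}(\im s)^4\le Cl^{-2}$. A point $\xi_j\in[l,l+1]$ forces $\im s\ge1/2$. The probability of a point in $[l,n^\epsilon]$ is therefore $O(1/l)$.

It follows that the largest eigenvalues below $E_{\max}$, centered at $E_0$, converge jointly to $(\mathfrak a_j)$ under $\PP_{E_0}$. We may replace $E_0$ by $\hL$, and then average over $E_0$. By Lemma \ref{lem:cover}, we may replace $\hL$ by $\rho(H)$. The last statement follows from the choice of $E_{\max}$.
\end{proof}

\section{Application to class averaging and geometric graphs}\label{sec:app}

We verify Assumption A, with a smaller $\delta$, for $H=S/q$ with $q=\sqrt K$. Then $\alpha=K/n$.

For $g\ne1$ the shift has trace zero. Hence, outside an event of negligible probability, the $2N_r$ shifts of two independent points $\xi,\xi'$ have pairwise inner products at most $p^{-1/3}$ in modulus. We restrict attention to such $\xi,\xi'$.

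Let $\xi_1,\dots,\xi_k$ be unit vectors with Gram matrix $\Gamma$. The vector $s=(\sqrt p\,\langle\xi_l,Z\rangle)_{l\le k}$ has density
\begin{equation}\label{eq:dens}
c_{p,k}(\det\Gamma)^{-1/2}\big(1-s^T\Gamma^{-1}s/p\big)_+^{(p-k-2)/2},\qquad c_{p,k}=(2\pi)^{-k/2}(1+O(1/p)).
\end{equation}
Let $k$ be fixed and $\Gamma=I+O(p^{-1/3})$. Split the coordinates into groups, and divide \eqref{eq:dens} by the product of the densities of the groups. The ratio is $1+O(p^{-1/4})$ for $|s|\le\log n$. It extends to a bounded analytic function on the complex ball $|s|\le p^{1/10}$. The event $|s|>\log n$ has negligible probability.

\subsection{On (A1) and (A3)}
Let $I_\xi(Z)=\{g:\sqrt p\,\langle\xi,g\circ Z\rangle\ge T\}$. Then $\EE|I_\xi|=\alpha$. By the ratio bound, the mixed factorial moments of $|I_\xi|$ and $|I_{\xi'}|$ of total order $k$ are $O(\alpha^k)$. In particular $\PP(I_\xi\ne\emptyset)=\alpha+O(\alpha^2)$, which is (A1).

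Likewise, both sets are nonempty with probability $\alpha^2(1+O(p^{-1/4}+\alpha))$. Given this event, the two optimal rotations are independent and uniform, up to $O(p^{-1/4}+\alpha)$ in total variation. Since $\sum_gg^2=0$ for $N_r\ge3$, and $A$ is real for $N_r\le2$, we obtain (A3).

\subsection{On (A2)}
Let $B=q^{i+j}A^i\bar A^j$. Then $|B|\le1$, and $B(\xi,\cdot)$ is supported on a set of measure at most $\alpha$. Let $\mathsf P_d$ be the projection onto polynomials of degree at most $d$ on the sphere. By hypercontractivity \cite{Be} and duality, $\mathsf P_d$ maps $L^{1+\varepsilon}$ to $L^k$ with norm bounded independently of $p$. So the kernel $B\mathsf P_d$ is $\prec\alpha$ at independent points. We claim that
\begin{equation}\label{eq:tail}
\text{for every $D$ there is $d$ such that }\|B(1-\mathsf P_d)\|\le n^{-D}\text{ for large }n.
\end{equation}

For a set $I$ of rotations, let $\phi(I)$ be $g^{i-j}$, where $g$ is the best rotation in $I$, and let $\phi(\emptyset)=0$. Then $B(\xi,\cdot)=\phi(I_\xi)$. M\"obius inversion gives $B=\sum_IB_I$, where
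\[
B_I(\xi,\cdot)=\mathbf 1\{I\subset I_\xi\}\sum_{I'\subset I}(-1)^{|I\setminus I'|}\phi(I').
\]
Keep only the terms with $|I|\le k$. The error vanishes when $|I_\xi|\le k$, and is at most $C|I_\xi|^k$ otherwise. Its squared $L^2(\mu)$ norm is therefore $O(\alpha^{k+1})$. We fix $k$ large. There remain polynomially many terms, so it suffices to prove \eqref{eq:tail} for each $B_I$.

The function $f=(1-\mathsf P_d)B_I(\xi,\cdot)$ depends only on the $|I|$ coordinates $s=(\sqrt p\,\langle\xi,g\circ Z\rangle)_{g\in I}$, because $\mathsf P_d$ commutes with rotations. It is orthogonal to polynomials of degree $d$ in $s$. The function $f'=B_I(\xi',\cdot)$ depends on the corresponding coordinates $s'$. Write $\int f\bar f'\,d\mu$ as an integral against the product of the laws of $s$ and $s'$, weighted by the density ratio. On $|(s,s')|\le\log n$, this ratio equals its Taylor polynomial of degree $d$ up to $O((p^{-1/10}\log n)^d)$. The polynomial integrates to zero against $f\bar f'$, and the complementary region contributes negligibly. Hence $\int f\bar f'\,d\mu\prec p^{-d/10}$. This integral is $1/n$ times the kernel of $B_I(1-\mathsf P_d)B_I^*$, so the Hilbert--Schmidt bound proves \eqref{eq:tail}.

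Truncating $B\mathsf P_d$ at height $n^{1/D}\alpha$ changes it negligibly. Letting $D$ tend to infinity slowly with $n$ gives (A2).

\subsection{On (A4), and proof of Theorem \ref{thm:app}}
Split $Af=\mathsf P_dAf+(1-\mathsf P_d)Af$. The first part has $L^k$ norm at most $C\|Af\|_2$. The second has $L^2$ norm at most $n^{-D}\|f\|_2$, by \eqref{eq:tail}, and $L^{2k}$ norm at most $Cn\|f\|_2$. Interpolation gives the inequality in (A4).

Let $A'(\xi,Z)=q^{-1}\sum_{g\in I_\xi(Z)}g$. By the Schur test, $\|A-A'\|=O(n\alpha^2/q)=o(1)$. The operator $A'$ is the product of two commuting operators. One is the projection $f\mapsto N_r^{-1}\sum_gg\,f(g^{-1}\circ\,\cdot)$. The other has the zonal kernel $(N_r/q)\mathbf 1\{\sqrt p\,\langle\xi,\xi'\rangle\ge T\}$. By the Funk--Hecke formula, its eigenvalue on harmonics of degree $j$ is
\[
\sqrt K\;\EE\big[\,C_j(\langle Z_1,Z_2\rangle)\ \big|\ \sqrt p\,\langle Z_1,Z_2\rangle\ge T\,\big],
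\]
where $C_j$ is the Gegenbauer polynomial with $C_j(1)=1$. For fixed $j$, the polynomial $p^{j/2}C_j(s/\sqrt p)$ converges to the monic Hermite polynomial. Also $T^2\sim2\log(nN_r/K)$. So this eigenvalue is $(1+o(1))\theta_j$. For $j$ beyond a fixed degree, the eigenvalues are uniformly $o(1)$, by comparing their multiplicities with the Hilbert--Schmidt norm. This proves (A4), and Theorem \ref{thm:main} gives the convergence in Theorem \ref{thm:app}. The projection does not annihilate all linear functions, so $(1+o(1))\theta_1$ is an eigenvalue of $A$, and Remark \ref{rem:sharp} applies to it.

Now let $\theta_1\le1-\delta$. If $N_r\ge2$, the projection annihilates constants, so $\|A\|\le1-\delta/2$ and there are no outliers. If $N_r=1$, the same holds for the centered kernel $A-\alpha/q$. That kernel also satisfies Assumption A, because each of its powers is a multiple of $A$ plus a constant. By interlacing, $H$ has at most one eigenvalue above $2+c_0$. It has one, since its largest eigenvalue is at least the average degree divided by $q$. \qed

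\appendix
\section{Technical results}

\subsection{Nearly orthogonal random vectors}
\begin{fact}\label{fact:orth}
Let $\xi,\xi'$ be independent copies of a random vector in a real Hilbert space, with $\langle\xi,\xi'\rangle\prec a^2$. Then $\langle\xi,v\rangle\prec a\|v\|$ for every $v$ independent of $\xi$.
\end{fact}

\begin{proof}
For even $k$, $\EE\langle\xi,v\rangle^k\le\|\EE\xi^{\otimes k}\|\,\|v\|^k=(\EE\langle\xi,\xi'\rangle^k)^{1/2}\|v\|^k$.
\end{proof}

\subsection{A crude bound on the norm}
\begin{lemma}\label{lem:norm}
Let $B$ be a Hermitian kernel with $\sup|B|^2+\int|B(Z_1,\cdot)|^2d\nu\prec a^2$. Then the matrix $(B(Z_x,Z_w)\mathbf 1_{x\ne w})$ has norm $\prec\|B\|+a$.
\end{lemma}

\begin{proof}
We follow \cite{RV}. The matrix is four times the average of its blocks $I\times I^c$ over subsets $I$, so it suffices to bound one block. Rudelson's inequality says that at most $n$ independent Hilbert space vectors with norms $\prec a$ satisfy $\|\sum v_xv_x^*\|\prec\|\sum\EE v_xv_x^*\|+a^2$. Apply it to the rows, given $(Z_w)_{w\notin I}$. This leaves the Gram matrix of the functions $B(\cdot,Z_w)\in L^2(\nu)$. A second application bounds its norm by $O_\prec(\|B\|^2+a^2)$.
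\end{proof}

\subsection{The universal cover}
\begin{lemma}\label{lem:cover}
With probability tending to one, $|\hL-\rho(H)|\le n^{-3/4}$.
\end{lemma}

\begin{proof}
For $\re b\ge2/3$, consider the system
\begin{equation}\label{eq:bp}
\frac1{g_{x\to x'}}=b+\langle g\rangle-\sum_{w\ne x'}|H_{xw}|^2g_{w\to x},\qquad
\frac1{g_x}=b+\langle g\rangle-\sum_{w}|H_{xw}|^2g_{w\to x},
\end{equation}
where $\langle g\rangle$ is the average of the $g_x$. View it as a fixed point problem in the sup norm, within distance $n^{-c/2}$ of the constant $1/b$. The map moves this constant by $O(n^{-c})$. After one step, its derivative acts as $b^{-2}\Wc+O(n^{-c'})$, for some $c'>0$.

By (A1) and (A3), the kernel $W-1/n$ has operator norm $\prec n^{-\delta/2}$. Lemma \ref{lem:norm} gives $\|\Wc\|\prec n^{-c}$, so the $k$-th matrix power of $\Wc$ has norm $\prec\sqrt n\,n^{-ck}$ on $\ell^\infty$. A fixed power of the map is therefore a contraction with polynomially small ratio. So \eqref{eq:bp} has a unique solution in this ball, analytic in $b$. Enlarging $J$ if necessary, $J$ iterations from $1/b$ approximate it within $n^{-10}$. The function $z(b)=b+\langle g\rangle=b+1/b+O(n^{-c})$ has a nondegenerate real minimum at some $b_0=1+o(1)$.

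We claim that $\rho(H)=z(b_0)$. On a rooted component of the cover, set $f=1$ at the root, and $f(w)=|H_{xw}|\,g_{w\to x}f(x)$ for each child $w$ of $x$. At $b=b_0$ this is a positive function with $|H|f\le z(b_0)f$. The Schur test gives $\rho(H)\le z(b_0)$. Conversely, let $\bar g(z)$ be the average over $x$ of the diagonal Green function of the cover. For large $z$, the Green functions of the cover and of its branches solve \eqref{eq:bp}. Hence $\bar g(z(b))=z(b)-b$ for large $b$. If $\rho(H)<z(b_0)$, this identity continues analytically to $b_0$, and differentiating there gives $0=-1$. The claim follows.

Next we compare $z(b)$ with $\hL(b)$. The iteration of \eqref{eq:bp} follows non-backtracking paths, while $r$ follows self-avoiding ones. The two recursions differ when a step returns to the path. They also differ in the averages that they subtract, but deleting a path changes these by $O_\prec(1/n)$, by Lemma \ref{lem:edge}. The row sums of $(|H_{xw}|^2)$ are bounded. So induction on the depth gives $z(b)-\hL(b)\prec(1+\mathcal C)/n$, where $\mathcal C$ is the sum of $\prod|H_{xw}|^2$ over cycles of length $3,\dots,J+1$. By (A1) and (A3), $\EE\,\mathcal C\le n^{o(1)}$.

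Hence, with probability tending to one, $|z(b)-\hL(b)|\le n^{-9/10}$ at $b_*$ and on a fine net of the circle $|b-1|=1/5$. By Lemma \ref{lem:edge}, $|z-L|\le n^{-2/5}$ on this circle. Since $L'(b_*)=0$, Cauchy's formula gives $z'(b_*)=O(n^{-2/5})$. Therefore $z(b_*)-z(b_0)=O(n^{-4/5})$, which proves the lemma.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} K. Bangachev and G. Bresler. On the Fourier coefficients of high-dimensional random geometric graphs. \emph{STOC}, 2024.
\bibitem{Be} W. Beckner. Sobolev inequalities, the Poisson semigroup, and analysis on the sphere $S^n$. \emph{Proc. Natl. Acad. Sci. USA} 89, 1992.
\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022.
\bibitem{CZ} Y. Cao and Y. Zhu. Spectra of high-dimensional sparse random geometric graphs. Preprint, 2025.
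\bibitem{Ch} S. Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} 138, 2007.
\bibitem{CL} G. Chen and X. Lyu. Tracy--Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.
\bibitem{CS} X. Cheng and A. Singer. The spectrum of random inner-product kernel matrices. \emph{Random Matrices Theory Appl.} 2, 2013.
\bibitem{EK} N. El Karoui. The spectrum of kernel random matrices. \emph{Ann. Statist.} 38, 2010.
\bibitem{EW} N. El Karoui and H.-T. Wu. Graph connection Laplacian and random matrices with random blocks. arXiv:1310.0188.
\bibitem{EW2} N. El Karoui and H.-T. Wu. Graph connection Laplacian methods can be made robust to noise. \emph{Ann. Statist.} 44, 2016.
\bibitem{EKYY} L. Erd\H{o}s, A. Knowles, H.-T. Yau and J. Yin. Spectral statistics of Erd\H{o}s--R\'enyi graphs I: local semicircle law. \emph{Ann. Probab.} 41, 2013.
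\bibitem{FM} Z. Fan and A. Montanari. The spectral norm of random inner-product kernel matrices. \emph{Probab. Theory Related Fields} 173, 2019.
\bibitem{HK} Y. He and A. Knowles. Fluctuations of extreme eigenvalues of sparse Erd\H{o}s--R\'enyi graphs. \emph{Probab. Theory Related Fields} 180, 2021.
\bibitem{HLY} J. Huang, B. Landon and H.-T. Yau. Transition from Tracy--Widom to Gaussian fluctuations of extremal eigenvalues of sparse Erd\H{o}s--R\'enyi graphs. \emph{Ann. Probab.} 48, 2020.
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
\bibitem{HY} J. Huang and H.-T. Yau. Edge universality of sparse random matrices. arXiv:2206.06580.
\bibitem{KNH} D. Kogan, S. Nandy and J. Huang. Extremal eigenvalues of random kernel matrices with polynomial scaling. arXiv:2410.17515.
\bibitem{LS} J. O. Lee and K. Schnelli. Local law and Tracy--Widom limit for sparse random matrices. \emph{Probab. Theory Related Fields} 171, 2018.
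\bibitem{LMSY1} S. Liu, S. Mohanty, T. Schramm and E. Yang. Testing thresholds for high-dimensional sparse random geometric graphs. \emph{STOC}, 2022.
\bibitem{LMSY2} S. Liu, S. Mohanty, T. Schramm and E. Yang. Local and global expansion in random geometric graphs. \emph{STOC}, 2023.
\bibitem{LY} Y. M. Lu and H.-T. Yau. An equivalence principle for the spectrum of random inner-product kernel matrices with polynomial scalings. arXiv:2205.06308.
\bibitem{MFM} R. Ma, Z. Fan and T. Misiakiewicz. Tracy--Widom--Airy statistics at each spectral edge for sample covariance matrices with non-linear data. arXiv:2612.21535.
\bibitem{MYZ} Y. Ma, L. Yu and W. Zhou. Sample covariance matrices under quadratic-form concentration: an anisotropic local law and Tracy--Widom fluctuations at a random edge. arXiv:2612.24223.
\bibitem{MMM} S. Mei, T. Misiakiewicz and A. Montanari. Generalization error of random feature and kernel methods: hypercontractivity and kernel matrix concentration. \emph{Appl. Comput. Harmon. Anal.} 59, 2022.
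\bibitem{RTTV} O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan. Dense subsets of pseudorandom sets. \emph{FOCS}, 2008.
\bibitem{RV} M. Rudelson and R. Vershynin. Sampling from large matrices: an approach through geometric functional analysis. \emph{J. ACM} 54, 2007.
\bibitem{SW} A. Singer and H.-T. Wu. Vector diffusion maps and the connection Laplacian. \emph{Comm. Pure Appl. Math.} 65, 2012.
\bibitem{SZSH} A. Singer, Z. Zhao, Y. Shkolnisky and R. Hadani. Viewing angle classification of cryo-electron microscopy images using eigenvectors. \emph{SIAM J. Imaging Sci.} 4, 2011.
\end{thebibliography}

\end{document}
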